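\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Ocal{{\mathcal O}}
\def\Scal{{\mathcal S}}
\def\Tcal{{\mathcal T}}
\def\Xcal{{\mathcal X}}
\def\ii{{\mathrm i}}
\def\ee{{\mathbf e}}
\newcommand\Perf{\Acal_g^{\mathrm{P}}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\ch{\operatorname{ch}}
\newcommand\td{\operatorname{td}}
\let\co\colon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

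\begin{document}

\title[The class $\lambda_g$ on toroidal compactifications]{The Top Chern Class of the Hodge Bundle\\ on Toroidal Compactifications of $\Acal_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the formula $\lambda_g=(-1)^g\zeta(1-2g)\,\delta_g$ of Ekedahl and van der Geer from degenerations of rank one to degenerations of all ranks. We deduce that on the perfect cone compactification $\lambda_g$ is represented by an effective boundary cycle in characteristic zero. On every toroidal compactification $(-1)^g\lambda_g$ is the constant term of a quasimodular form whose other coefficients are the cycles of abelian varieties receiving a map from a fixed elliptic curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Acal_g$ be the moduli stack of principally polarized complex abelian varieties of dimension $g\ge1$ and let $\tilde\Acal_g$ be a toroidal compactification. The invariant differentials of the semi-abelian varieties parametrized by $\tilde\Acal_g$ form the Hodge bundle $\EE$, cf.\ \cite{FC}. We write $\lambda_g$ for its top Chern class, capped with the fundamental class. Chow groups are graded by codimension and have rational coefficients.

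By \cite{vdG} the class $\lambda_g$ vanishes on $\Acal_g$. Ekedahl and van der Geer \cite{EG1,EG2,EG3} asked for its order in the integral Chow group, and for a boundary cycle that represents it on $\tilde\Acal_g$. The order has now been determined by Bishop and Zeng \cite{BZ}, and we shall deal with the second question. In \cite[\S6]{EG1} and \cite{EG3} it is answered on the open part $\Acal_g'$ where the torus rank is at most one:
\begin{equation}\label{EG}
(-1)^g\lambda_g=\zeta(1-2g)\,\delta_g\qquad\text{in } CH^g(\Acal_g').
\end{equation}
Here $\delta_g$ is the stack class of the locus of trivial extensions of an abelian variety by $\GG_m$. It is also the class of the locus of products with a fixed general elliptic curve. Furthermore, a positive multiple of $\lambda_g$ is effective on all of $\tilde\Acal_g$ in characteristic $p$, and \cite[\S4]{EG1} leaves open whether this is so in characteristic zero.

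We extend both readings of \eqref{EG} to complete compactifications. The perfect cone compactification $\Perf$ has boundary cycles $\delta_\sigma(x)$ of codimension $g$, defined by asking that a character $x$ of the torus part extend to the semi-abelian variety. They are indexed by the cones $\sigma$ whose dimension $r$ equals their rank. We show that they depend quasi-polynomially on $x$ and that
\begin{equation}\label{intro1}
(-1)^g\lambda_g=\sum_\sigma(-1)^{r-1}\sum_{x_1,\dots,x_r\ge1}\frac{\delta_\sigma(x)}{(x_1\cdots x_r)^{s}}\,\bigg|_{s=-1}\qquad\text{in } CH^g(\Perf)
\end{equation}
(Theorem \ref{perfect}). On $\Acal_g'$ this reduces to \eqref{EG}. We then prove that $\lambda_g$ is a finite combination of the $\delta_\sigma(x)$ with \emph{positive} coefficients (Theorem \ref{effective}). This settles the question of effectivity on $\Perf$ for all $g$. Finally, let $z_d$ be the closure of the cycle of abelian varieties with a homomorphism of degree $d$ from a fixed very general elliptic curve. On \emph{every} toroidal compactification the series
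\begin{equation}\label{intro2}
(-1)^g\lambda_g+\sum_{d\ge1}z_d\,q^d
\end{equation}
is a quasimodular form of weight $2g$ with values in the Chow group (Theorem \ref{modular}). So $\lambda_g$ is a universal finite combination of the $z_d$; for instance $20160\,\lambda_3=z_3-8z_2+60z_1$. On an arbitrary toroidal compactification we do not prove that $\lambda_g$ is effective.

Riemann--Roch expresses $\lambda_g$ in any rank as the push-forward of a Todd class \cite[\S6]{EG1}. For curves there are explicit formulas in terms of decorated boundary strata, see \cite{JPPZ,MPS}. The tautological classes of degenerating abelian varieties are studied in \cite{GZ} for rank one and in \cite{BFIM} for any rank. Our aim is that of \eqref{EG}: to represent $\lambda_g$ by subvarieties with a modular description. As in \cite{EG1} we apply Riemann--Roch to a compactified family and use Mumford's calculation of the Todd class at a node \cite{M3}. What makes this work in higher rank is that on $\Perf$ the complexes that occur are supported in codimension $g$. The proof of quasimodularity follows the strategy of Oberdieck and Pixton \cite{OP} for Gromov--Witten classes of an elliptic curve: degenerate the curve and use polynomiality. See \cite{Li} for related results in genus $2$ and $3$, and \cite{GL,IL} for modularity on the open stack $\Acal_g$ when the elliptic curve varies.

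\section{Some cycles in the boundary}

We recall the structure of the boundary from \cite{FC,Pi}. Let $W$ be a primitive isotropic sublattice of rank $r$ of the symplectic lattice $\Lambda=\ZZ^{2g}$. Put $X=\Lambda/W^\perp=\Hom(W,\ZZ)$ and $T=W\otimes\GG_m$, and let $S^2W$ be the lattice of symmetric bilinear forms on $X$. Near the cusp $W$ an abelian variety is a quotient $G/u(X)$. Here $G$ is the extension by $T$ of a principally polarized abelian variety $A'$ of dimension $g-r$ given by a homomorphism $c\co X\to A'$, and $u\co X\to G$ is a symmetric lift of $c$. The triples $(A',c,u)$ form a torsor $\Xi_W$ under $S^2W\otimes\GG_m$ over the stack of pairs $(A',c)$. A cocharacter $Q\in S^2W$ acts on $u(x)$ through $Q(x,\cdot)\in W$.

A character $x\in X$ of $T$ extends to $G$ if and only if $c(x)=0$. In that case $u(x)\in T$, and for $y\in X$ we put
$$b(x,y)=y(u(x))=x(u(y))\in\CC^*.$$

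A cone $\sigma$ of an admissible fan has \emph{rank} $r$ if its interior consists of positive definite forms in such an $S^2W_\RR$. Let $\Xi_\sigma$ be the quotient of $\Xi_W$ by the subtorus spanned by $\sigma$, and let $\Aut\sigma$ be the stabilizer of $\sigma$ in $\mathrm{GL}(W)$. The stratum of $\sigma$ is $[\Xi_\sigma/\Aut\sigma]$. It has codimension $\dim\sigma$, and the semi-abelian variety over it is $G$.

The compactification $\Perf$ is given by the cones over the faces of the convex hull of the forms $v^2=v\otimes v$ with $v\in W$ primitive, cf.\ \cite{SB}. We use only that it is projective and that all its rays have rank one. We call a cone \emph{diagonal} if it is spanned by $v_1^2,\dots,v_r^2$ with $v_1,\dots,v_r$ primitive and linearly independent. For such a cone the coordinates $x_i=\langle v_i,x\rangle$ embed $X$ in $\ZZ^r$, as the annihilator of the finite group
$$H_\sigma=W/(\ZZ v_1+\dots+\ZZ v_r)\subset(\QQ/\ZZ)^r.$$

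\begin{lemma}\label{codim}
Let $\sigma$ be a cone all of whose rays have rank one, and let $0\ne x\in X$.

i) The locus $c(x)=0$ in the stratum of $\sigma$ is smooth. Its codimension in the compactification is at least $g$, with equality if and only if $\sigma$ is diagonal.

ii) Suppose that $\sigma$ is diagonal and that $0\neq y\in X$ satisfies $x_iy_i=0$ for all $i$. Then $b(x,y)$ is a function on this locus, and the subset where it equals $1$ has codimension $g+1$ in the compactification.
\end{lemma}

\begin{proof}
The map $c\mapsto c(x)$ is smooth and surjective, so the codimension in i) is $\dim\sigma+g-r$. Among the rays $v^2$ of $\sigma$ there are $r$ with independent vectors $v$, and hence $\dim\sigma\ge r$. In case of equality all forms in $\sigma$ are diagonal in this basis, and then there is no further ray of rank one. In ii) the torus acts on $b(x,y)$ through the character $Q\mapsto Q(x,y)$, which is non-trivial and vanishes on $\sigma$.
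\end{proof}

\begin{definition}
Let $\sigma\neq0$ be a diagonal cone of $\Perf$, and let $\mu_\sigma$ be the index of $\sum\ZZ v_i^2$ in its saturation in $S^2W$. For $0\ne x\in X$ let $B_\sigma(x)$ be the cycle on $\Perf$ obtained by pushing $\{c(x)=0\}\subset\Xi_\sigma$ forward to the stratum and taking the closure. We put
$$\delta_\sigma(x)=\frac{|H_\sigma|}{\mu_\sigma\,|\Aut\sigma|}\,[B_\sigma(x)]\in CH^g(\Perf),$$
and $\delta_\sigma(x)=0$ for $x\in\ZZ^r\setminus X$. If $\sigma$ is a ray, then $\delta_\sigma(1)$ restricts to $\delta_g$ on $\Acal_g'$.
\end{definition}

Write $\ee(\gamma)=e^{2\pi\ii\gamma}$. A \emph{quasi-polynomial} on $\ZZ^r$ is a finite sum of functions $\ee(\gamma\cdot x)P(x)$ with $\gamma\in(\QQ/\ZZ)^r$ and $P$ a polynomial with values in a vector space. For a quasi-polynomial $f$ we define
$$Rf=\sum_{x_1,\dots,x_r\ge1}f(x)\,(x_1\cdots x_r)^{-s}\,\Big|_{s=-1}$$
by analytic continuation, and we write $R_K$ when the sum is taken only over the variables in a set $K$. These operations preserve rationality. In one variable the classical evaluation of the Lerch zeta function at negative integers gives
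\begin{equation}\label{Lerch}
R\bigl(\ee(\gamma x)P(x)\bigr)=\bigl(\kappa_\gamma(\partial)P\bigr)(0),\qquad \partial=d/dx,
\end{equation}
where $\kappa_\gamma$ is the power series
\begin{equation}\label{kappa}
\kappa_\gamma(a)=\sum_{0\ne\nu\in\gamma+\ZZ}\frac1{(a+2\pi\ii\nu)^2}=\frac{\ee(\gamma)e^a}{(1-\ee(\gamma)e^a)^2}-\frac{[\gamma=0]}{a^2}.
\end{equation}
Here $[\gamma=0]$ is $1$ for $\gamma=0$ and $0$ otherwise. As $\kappa_{-\gamma}(-a)=\kappa_\gamma(a)$, the functional $R$ is invariant under sign changes as well as permutations of the variables.

\section{A flat compactification of the universal family}

Choose $n\ge3$ so large that $v\not\equiv\pm v'\bmod n$ whenever $v^2$ and $v'^2$ span distinct rays of one perfect cone. The rays of a cone then lie in distinct orbits under the principal congruence subgroup $\Gamma(n)$. Successive star subdivisions at the finitely many orbits of rays give a projective simplicial $\Gamma(n)$-admissible fan $\Sigma$ with no new rays. Let $S$ be the corresponding compactification of level $n$. Its lattices are the $nS^2W$. For each ray we fix the sign of $v$ in a $\Gamma(n)$-invariant way.

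We compactify the universal family by Mumford's construction \cite{M2,FC,Pi}, applied to a generic hyperplane arrangement; for such arrangements compare \cite{EGS}. We need a fan in the space of pairs $(Q,w)$, with $w\in W_\RR$ in the image of $Q$. The lattice is $nS^2W\oplus W$, and $x\in X$ acts by $w\mapsto w+Q(x,\cdot)$. The rays will be spanned by
$$\rho(v,k)=(nv^2,kv),\qquad k\in\ZZ.$$
Choose small general rational numbers $\epsilon(v,k)$ depending only on the orbit of $v$ and on $k\bmod n$. The convex function $\phi_v(t)=\max_k\bigl(kt-k^2/2-\epsilon(v,k)\bigr)$ has slope $k$ on an interval close to $[k-\frac12,k+\frac12]$.

Let $\sigma\in\Sigma$ have rays $v_i^2$, and let $y\in X_\RR$. We let $\sigma(y)$ be the cone spanned by the $\rho(v_i,k)$ for which $k$ is a slope of $\phi_{v_i}$ at $\langle v_i,y\rangle$. For each $i$ there is one such $k$, or there are two consecutive ones. The $v_i$ for which there are two are linearly independent. Indeed, a relation between them would give a relation between the break points of the $\phi_{v_i}$, and this is excluded by finitely many conditions on $\epsilon$. Hence $\sigma(y)$ is simplicial. For $Q=\sum\ell_i\,nv_i^2\in\sigma$ put
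$$\Phi(Q,w)=\max_y\Bigl(\langle w,y\rangle-\sum_i\ell_i\,\phi_{v_i}(\langle v_i,y\rangle)\Bigr).$$
The maximum is attained at $y$ exactly when $(Q,w)\in\sigma(y)$. So the $\sigma(y)$ and their faces form a complete admissible fan, on which $\Phi$ is strictly convex over each $\sigma$. We have $\Phi(\rho(v,k))=k^2/2+\epsilon(v,k)$, so that $\Phi-\frac n2Q^{-1}(w,w)$ is invariant under $X$. Thus $\Phi$ is a polarization function and the resulting family is projective over $S$.

Since both fans are simplicial, the two varieties are the coarse spaces of smooth Deligne--Mumford stacks, whose charts have one boundary coordinate for each primitive generator of a cone. Generators map to generators, so we get a morphism of these stacks
$$\pi\co\Xcal\to\Scal.$$
From now on $I$ and $J$ run through the $\Gamma(n)$-orbits of diagonal cones of $\Sigma$, including the zero cone $\emptyset$. Distinct faces of a cone lie in distinct orbits. We write $I\subset J$ for faces, $i\in I$ for rays and $|I|$ for the rank. The lattices of $I$ are $W_I$ and $X_I$, and its closed stratum is $\Scal_I$. The following properties are read off from the fans.

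\smallskip
(a) The inverse image of a boundary divisor $\Delta_i$ of $\Scal$ is $\sum_{k\in\ZZ/n}D_{i,k}$. For fixed $i$ only consecutive $D_{i,k}$ meet, and no three do. In local coordinates $\pi$ is the product of a smooth map and of maps $t_i=\xi_i\eta_i$; in particular it is flat. The semi-abelian scheme acts on $\Xcal$ and preserves each $D_{i,k}$. This action identifies the relative logarithmic tangent bundle with $\pi^*\EE^\vee$, whence
\begin{equation}\label{todd}
\td(T_\pi)=\pi^*\td(\EE^\vee)\prod_i\frac{\prod_k\td(D_{i,k})}{\td(\sum_kD_{i,k})},\qquad \td(a)=\frac a{1-e^{-a}}.
\end{equation}

(b) For $k\in\ZZ^I$ the vectors $\rho(v_i,k_i)$, $\rho(v_i,k_i+1)$ with $i\in I$ span a cone. Let $\Xcal_I$ be the disjoint union of the closed strata of these cones. It has codimension $2|I|$ and is flat over $\Scal_I$. Its components are indexed by $\ZZ^I/nX_I$, so there are $n^{|I|}|H_I|$ of them. We write $\pi_I\co\Xcal_I\to\Scal$ for the projection. The normal bundle is the sum of the line bundles $L_i=\Ocal(D_{i,k_i+1})$ and $L_i'=\Ocal(D_{i,k_i})$, whose first Chern classes satisfy $a_i+a_i'=\pi_I^*\Delta_i$.

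(c) Let $J$ be maximal such that a given point lies on $\Xcal_J$. The automorphisms of the point that become trivial in $\Scal$ form the group $H_J$, because $\rho(v,k+1)-\rho(v,k)=(0,v)$. An element $\gamma$ acts on $L_j$ and $L_j'$ by $\ee(\gamma_j)$ and $\ee(-\gamma_j)$.

(d) Near a point of the open stratum of $J$ a chart of $\Scal$ is the product of an open piece of the stratum and a polydisc with coordinates $t_j$. On it
\begin{equation}\label{local}
u(x)=u_0(x)\prod_{j\in J}v_j(t_j)^{nx_j},
\end{equation}
with $(A',c,u_0)$ independent of the $t_j$. Let $\Tcal$ be the toric surface with rays $(1,k)$, $k\in\ZZ$, whose special fibre $\Tcal_0$ is an infinite chain of projective lines. Over the chart $\Xcal$ is the analytic quotient of $G\times^T[\Tcal^J/H_J]$ by $u(X_J)$.

\smallskip
If $S'$ is a smooth toroidal compactification of sufficiently divisible level whose fan refines $\Sigma$, then $S'\to S$ lifts to a map $\psi\co S'\to\Scal$. It is proper, it is \'etale over the interior, and it maps each stratum smoothly onto a stratum.

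\begin{lemma}\label{O}
We have $\ch_g(R\pi_*\Ocal_\Xcal)=\lambda_g$.
\end{lemma}

\begin{proof}
As $\psi^*$ is injective and $\pi$ is flat we may pull back to $S'$. The pulled back family has local equations $\xi_i\eta_i=\text{monomial}$, so its coarse space has toric, hence rational, singularities. The direct images of its structure sheaf are therefore those of any toroidal compactification of the universal family over $S'$. These are the $\Lambda^j\EE^\vee$ by \cite[VI.1.1]{FC}, see also \cite{La}. The Borel--Serre formula $\sum(-1)^j\ch(\Lambda^j\EE^\vee)=\lambda_g\td(\EE)^{-1}$ finishes the proof.
\end{proof}

\section{A representative cycle for $\lambda_g$ on the perfect cone compactification}

For $I\ne\emptyset$ and $0\ne x\in X_I$ let $B_I(x)\subset\Scal$ be the closure of the substack $c(x)=0$ of the open stratum of $I$. We put
$$\beta_I(x)=n^{|I|}\,|H_I|\,[B_I(x)]\in CH^g(\Scal),$$
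and $\beta_I(x)=0$ for $x\in\ZZ^I\setminus X_I$. We also put $\beta_\emptyset=(-1)^g\lambda_g$. For $x\in\ZZ^I$ write $L^x=\bigotimes L_i^{x_i}$ and $K_I(x)=R\pi_{I*}L^x$.

\begin{lemma}\label{support}
For $I\neq\emptyset$ and $0\ne x\in\ZZ^I$ we have $\ch_mK_I(x)=0$ if $m<g$, and $\ch_gK_I(x)=(-1)^{g-|I|}\beta_I(x)$.
\end{lemma}

\begin{proof}
If $x\notin X_I$, then $H_I$ acts non-trivially on $L^x$ at every point, and $K_I(x)=0$. So let $x\in X_I$. By flatness the support of $K_I(x)$ consists of the points $p\in\Scal_I$ for which $L^x$ has non-zero cohomology on the fibre $F$ of $\pi_I$.

The semi-abelian variety $G$ at $p$ acts on this cohomology. The cocharacter $v_i$, for $i\in I$, acts on the local coordinates $\xi_i,\eta_i$ with weights $1,-1$ and fixes the others. It therefore acts trivially on $F$ and, up to a common sign, with weight $x_i$ on $L^x$. A common eigenvector in the cohomology thus gives a character of $G$ that is non-trivial on its torus part. Hence the support is contained in the countable union of the loci of Lemma \ref{codim}~i). It has codimension at least $g$, which gives the first assertion. Moreover, each component of codimension $g$ has its generic point in the stratum of a diagonal cone $J\supset I$.

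Let $p$ lie in such a stratum. Let $\tilde x\in\ZZ^J$ be the extension of $x$ by zero and let $X'=\{y\in X_J: y_i=0\text{ for }i\in I\}$. By (d), a connected component of $F$ is a quotient $\tilde F/X'$, where $\tilde F\to A'$ is a fibre bundle with fibre $[\Tcal_0^{J\setminus I}/H_J]$. On $\Tcal_0^{J\setminus I}$ the bundle $L^x$ is generated by $\prod_{i\in I}\xi_i^{-x_i}$, which has weight $-\tilde x$, and the cohomology of the structure sheaf consists of the constants. So the derived direct image of $L^x$ on $A'$ is zero unless $\tilde x\in X_J$. In that case it is the line bundle of functions of weight $-\tilde x$ on $G$, that is, the Poincar\'e bundle at the point $\pm c(\tilde x)$.

This line bundle has no cohomology unless $c(\tilde x)=0$. If $c(\tilde x)=0$, then $y\in X'$ acts on $H^*(\tilde F,L^x)=H^*(A',\Ocal)$ by the scalar $b(\tilde x,y)^{-1}$, since translations act trivially on $H^*(A',\Ocal)$. By the Cartan--Leray spectral sequence $p$ can lie in the support only if $b(\tilde x,y)=1$ for all $y\in X'$. For $J\ne I$ we have $X'\neq0$, and Lemma \ref{codim}~ii) shows that this happens only in codimension greater than $g$.

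There remains the open stratum of $I$. Over it each of the $n^{|I|}|H_I|$ components of $\Xcal_I$ is a gerbe over $A'$. Locally on the base $L^x$ descends to the pull back of the Poincar\'e bundle by $\pm c(x)$. The derived direct image of the Poincar\'e bundle is a line bundle on the zero section, placed in degree $g-|I|$, see \cite[\S13]{M1}. As $c(x)$ is smooth, each component contributes $(-1)^{g-|I|}[B_I(x)]$ to $\ch_g$.
\end{proof}

We now define, for $x\in\RR^J$ and $x\in\ZZ^J$ respectively,
$$\Theta_J(x)=\frac{(-1)^{g-|J|}}{(2g-2|J|)!}\,\pi_{J*}\Bigl(\bigl(\textstyle\sum_{j\in J}x_ja_j\bigr)^{2g-2|J|}\Bigr),\qquad
\theta_J(x)=\sum_{\gamma\in H_J}\ee(\gamma\cdot x)\,\Theta_J(x).$$
Thus $\Theta_J$ is a homogeneous polynomial of degree $2g-2|J|$ with coefficients in $CH^g(\Scal)$, and $\Theta_\emptyset=0$. The quasi-polynomial $\theta_J$ equals $|H_J|\,\Theta_J$ on $X_J$ and vanishes elsewhere.

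\begin{proposition}\label{master}
For $I\ne\emptyset$ and $0\ne x\in\ZZ^I$, and also for $I=\emptyset$, we have
\begin{equation}\label{mastereq}
\beta_I(x)=\sum_{J\supset I}\bigl(R_{J\setminus I}\,\theta_J\bigr)(x).
\end{equation}
\end{proposition}

\begin{proof}
We use To\"en's Riemann--Roch theorem \cite{To} in the following form. Let $f$ be a morphism of smooth Deligne--Mumford stacks with projective coarse spaces, and let $L$ be a line bundle on the source. Then $\ch(Rf_*L)$ is the sum, over the components $(Z,\gamma)$ of the relative inertia stack, of
$$(f|_Z)_*\Bigl(\gamma(L)\,e^{c_1(L)}\,\td(T_{f|_Z})\prod(1-\zeta^{-1}e^{-a})^{-1}\Bigr).$$
Here $\gamma(L)$ is the eigenvalue of $\gamma$ on $L$. The product runs over the Chern roots $a$ of the normal bundle of $Z$, and $\zeta$ is the corresponding eigenvalue.

Take $f=\pi_I$. By (c) the relative inertia stack is the disjoint union of the $(\Xcal_{J'},\gamma)$, where $J'\supset I$, $\gamma\in H_{J'}$ and $\gamma_j\ne0$ for all $j\in J'\setminus I$. Each such $j$ contributes the factor $h_{\gamma_j}(a_j,a_j')$, where
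$$h_\gamma(a,a')=(1-\ee(-\gamma)e^{-a})^{-1}(1-\ee(\gamma)e^{-a'})^{-1}\qquad(\gamma\ne0).$$
Up to a class from $\Scal$, the Todd class of $\pi_{J'}$ is the product of the factors of \eqref{todd} with index $j\notin J'$. Define the power series $h_0$ by
$$\td(a)\td(a')/\td(a+a')=1+aa'\,h_0(a,a').$$
By the intersection pattern in (a), the factor with index $j$ is
$$1+\sum_kD_{j,k+1}D_{j,k}\,h_0(D_{j,k+1},D_{j,k}).$$
Expanding the product gives a sum over the $\Xcal_J$ with $J\supset J'$. Since $W_{J'}$ is primitive in $W_J$,
\begin{equation}\label{subgroup}
H_{J'}=\{\gamma\in H_J:\gamma_j=0\text{ for }j\notin J'\}.
\end{equation}
So for fixed $J$ the pairs $(J',\gamma)$ correspond to the elements of $H_J$, and we get
\begin{equation}\label{RR}
\ch K_I(x)=\sum_{J\supset I}\sum_{\gamma\in H_J}\ee(\gamma\cdot x)\,U_{J,\gamma}\;\pi_{J*}\Bigl(e^{x\cdot a}\prod_{j\in J\setminus I}h_{\gamma_j}(a_j,a_j')\Bigr).
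\end{equation}
Here $x$ is extended by zero, and $U_{J,\gamma}$ is a class on $\Scal$ that has constant term $1$ and is independent of $x$.

The map $\pi_{J*}$ takes codimension $l$ to codimension $l+2|J|-g$. Let $I\neq\emptyset$ and restrict $x$ to a sublattice of finite index on which all $\ee(\gamma\cdot x)$ equal $1$. The part of \eqref{RR} of codimension $m$ is then a polynomial in $x$ of degree at most $l=m+g-2|I|$. Its part of degree $l$ is $|H_I|\,\pi_{I*}((x\cdot a)^l)/l!$. For $m<g$ the polynomial vanishes, by Lemma \ref{support}. Hence, for every $I$, the map $\pi_{I*}$ kills all monomials in the $a_i$ of degree less than $2g-2|I|$. (For $I=\emptyset$ this says that $\pi_*1=0$.)

By the projection formula, classes of positive codimension from $\Scal$ therefore do not contribute to the part of \eqref{RR} of codimension $g$. In that part we may replace $U_{J,\gamma}$ by $1$ and $a_j'$ by $-a_j$. By \eqref{kappa} we have $h_\gamma(a,-a)=-\kappa_\gamma(a)$ for all $\gamma$, including $\gamma=0$. Thus
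$$(-1)^{g-|I|}\ch_gK_I(x)=\sum_{J\supset I}\sum_{\gamma\in H_J}\ee(\gamma\cdot x)\Bigl(\prod_{j\in J\setminus I}\kappa_{\gamma_j}(\partial_j)\,\Theta_J\Bigr)(x,0).$$
We conclude by \eqref{Lerch} and Lemmas \ref{O} and \ref{support}.
\end{proof}

\begin{theorem}\label{perfect}
For each diagonal cone $\sigma\neq0$ of $\Perf$, of rank $r$, the function $\delta_\sigma$ agrees on $\ZZ^r\setminus\{0\}$ with a quasi-polynomial of degree at most $2g-2r$. In $CH^g(\Perf)$ we have
$$(-1)^g\lambda_g=\sum_\sigma(-1)^{\dim\sigma-1}R\,\delta_\sigma,$$
where $\sigma$ runs through the finitely many $\mathrm{Sp}_{2g}(\ZZ)$-orbits of such cones.
\end{theorem}

\begin{proof}
By \eqref{mastereq} we may regard $\beta_I$ as a quasi-polynomial of degree at most $2g-2|I|$, and
\begin{equation}\label{mobius}
\sum_I(-1)^{|I|}R\beta_I=\sum_JR\theta_J\sum_{I\subset J}(-1)^{|I|}=\theta_\emptyset=0.
\end{equation}
We push this forward along $\Scal\to\Perf$, which has degree $N=|\mathrm{Sp}_{2g}(\ZZ/n)|$. If $I$ is not a cone of the perfect cone fan, its interior lies in the interior of a cone that is not diagonal. Then $\beta_I(x)$ maps to zero by Lemma \ref{codim}~i).

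Over the stratum of a diagonal cone $\sigma$ the map $S\to\Perf$ is finite, with inertia of order $n^r$, and $\Scal\to S$ has stabilizers of order $\mu_\sigma$. The strata of $\Scal$ that lie over it therefore map to $\Xi_\sigma$ with total degree $N/(n^r\mu_\sigma|\Aut\sigma|)$. The locus $c(x)=0$ in each of them is the inverse image of that in $\Xi_\sigma$. So, up to signs and order of the variables, each of the corresponding $\beta_I$ maps to a positive multiple of $\delta_\sigma$, and the multiples add up to $N$. Both assertions follow.
\end{proof}

\begin{example}\label{low}
i) On $\Acal_g'$ only the ray remains. By \eqref{mastereq} its quasi-polynomial becomes homogeneous there, hence equal to $x^{2g-2}\delta_g$, and we recover \eqref{EG}.

ii) For $g\le3$ there is one diagonal cone of each rank $r$, spanned by the squares of a basis of $W$. We write $\delta(x_1,\dots,x_r)$ for its function, which is symmetric and even in each variable. For $g=2$ formula \eqref{mastereq} gives $\delta(x)=x^2\delta(1)+\frac16(x^2-1)\delta(1,0)$, and we find Mumford's relation \cite{M3}
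$$120\,\lambda_2=\delta(1)+\delta(1,0).$$

iii) For $g=3$ put $C=\delta(1,0,0)$. By \eqref{mastereq} there are classes $U$ and $V$ with $\delta(x_1,x_2)=(x_1^2+x_2^2)U-\frac14C$ and $\delta(x)=x^4V+(\frac1{60}-\frac16x^2)U+\frac1{48}C$. This gives
$$1008\,\lambda_3=4\,\delta(1)+2\,\delta(1,0)+\delta(1,0,0).$$
\end{example}

\section{An effective representative cycle for $\lambda_g$}

The positivity seen in Example \ref{low} holds in every genus. It comes from an integral formula in which no signs occur.

\begin{lemma}\label{integral}
In $CH^g(\Scal)\otimes\RR$ we have
$$\lambda_g=\sum_{J\ne\emptyset}\int_{\RR^J}w_J(t)\,\Theta_J(t)\,dt,$$
where the functions $w_J$ are bounded, rapidly decreasing and positive almost everywhere.
\end{lemma}

\begin{proof}
For real $\nu\neq0$ and small $a$ we have
$$(a+2\pi\ii\nu)^{-2}=-\int_{\nu t>0}|t|\,e^{-2\pi\nu t}e^{\ii at}\,dt.$$
Hence $\kappa_\gamma(a)=-\int_\RR w_\gamma(t)e^{\ii at}dt$, where
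$$w_\gamma(t)=|t|\sum_{\nu\in\gamma+\ZZ,\ \nu t>0}e^{-2\pi\nu t}.$$
So $(\kappa_\gamma(\partial)P)(0)=-\int w_\gamma(t)P(\ii t)\,dt$ for every polynomial $P$. Put $w_J(t)=\sum_{\gamma\in H_J}\prod_jw_{\gamma_j}(t_j)$. Since $\Theta_J(\ii t)=(-1)^{g-|J|}\Theta_J(t)$, we get $R\theta_J=(-1)^g\int w_J\Theta_J\,dt$. Now apply \eqref{mastereq} with $I=\emptyset$.
\end{proof}

\begin{theorem}\label{effective}
In $CH^g(\Perf)$ the class $\lambda_g$ is a finite linear combination of the classes $\delta_\sigma(x)$ with positive rational coefficients. In particular, a positive multiple of $\lambda_g$ is rationally equivalent to an effective cycle in the boundary. The same holds on the smooth stack $\Scal$, with the classes $\beta_I(x)$ for $I\neq\emptyset$ and $x\neq0$.
\end{theorem}

\begin{proof}
It suffices to treat $\Scal$. Let $V\subset CH^g(\Scal)\otimes\RR$ be the span of the coefficients of all the $\Theta_J$. It has finite dimension, and by \eqref{mastereq} it contains $\lambda_g$ and all the $\beta_I(x)$. Let $C\subset V$ be the convex cone generated by the $\beta_I(x)$ with $I\ne\emptyset$ and $x\neq0$.

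Suppose that $\lambda_g\notin C$. Then there is a non-zero linear form $\varphi$ on $V$ with $\varphi\ge0$ on $C$ and $\varphi(\lambda_g)\le0$; this does not require $C$ to be closed. For $0\neq x\in X_I$ the terms with $J\neq I$ in \eqref{mastereq} have lower degree, so
$$\lim_{m\to\infty}m^{2|I|-2g}\beta_I(mx)=|H_I|\,\Theta_I(x).$$
By homogeneity and continuity $\varphi\circ\Theta_I\ge0$ on $\RR^I$. Lemma \ref{integral} now forces every polynomial $\varphi\circ\Theta_I$ to vanish. Then $\varphi=0$, a contradiction.

Thus $\lambda_g$ is a non-negative real combination of finitely many $\beta_I(x)$. All these classes are rational, so the coefficients can be taken rational.
\end{proof}

\begin{remark}
In characteristic $p$ the effective representative of \cite{vdG} is a complete subvariety of $\Acal_g$. Over $\CC$ there is no complete subvariety of codimension $g$ when $g\ge3$, by \cite{KS}. The cycle just found lies entirely in the boundary.
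\end{remark}

\section{A representative cycle for $\lambda_g$ on any toroidal compactification}

Let $E$ be an elliptic curve and $d\ge1$. Consider the stack of pairs $(A,f)$, where $f\co E\to A$ is a homomorphism that pulls the polarization back to one of degree $d$. It is finite over $\Acal_g$. If $E=\CC/(\ZZ+\ZZ\omega)$, then $f$ is given by two lattice vectors $v,v'$ with symplectic product $d$ such that $v'=\omega v$ in the Lie algebra of $A$. So the stack is smooth and its image has codimension $g$. We take $E$ very general and let $z_d$ be the class of the closure of the push-forward of this stack, in whichever compactification we are considering. For example, $z_1$ is twice the stack class of the closure of $\Acal_{g-1}\times\{E\}$.

\begin{lemma}\label{degenerate}
In $CH^g(\Scal)$ we have
$$z_d=\sum_{I\neq\emptyset}\ \sum_{x,v}\ \prod_{i\in I}|x_i|\cdot\beta_I(x),$$
where the finite inner sum runs over the $x\in X_I$ and $v=\sum\nu_iv_i\in W_I$ with $\nu_ix_i>0$ for all $i$ and $\sum\nu_ix_i=d$.
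\end{lemma}

\begin{proof}
As $j(E)$ varies our cycles sweep out an algebraic cycle, whose closure we take in $\Scal\times\PP^1$. Then $z_d$ is the class of its fibre over $j=\infty$, which has pure codimension $g$.

Along a trait, homomorphisms of semi-abelian schemes extend from the generic point \cite[I.2.7]{FC}. At a point of this fibre the dual map $\hat f\co A\to E$ therefore specializes to a character $G\to\GG_m$. It is non-trivial because $\hat f\circ f=d$. By Lemma \ref{codim}~i) every component of the fibre is a component of some $B_I(x)$. We compute the multiplicity at a very general point $p$ of such a component, in the chart (d).

Near $p$ the Hodge norms of the lattice vectors outside $W_I$ are bounded away from zero, while $\|v\|^2=d/\operatorname{Im}\omega$. So $v\in W_I$ as soon as $q_E=\ee(\omega)$ is small. Let $x\in X_I$ be the image of $v'$. The homomorphisms $f$ then correspond to the pairs $(v,x)\in W_I\times X_I$ with $\langle v,x\rangle=d$ and $u(x)=v(q_E)$. By \eqref{local} the last condition reads
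\begin{equation}\label{branch}
c(x)=0,\qquad u_0(x)\prod_{i\in I}v_i(t_i)^{nx_i}=v(q_E)\quad\text{in }T.
\end{equation}
The parameter $q_E$ is a local coordinate at $j=\infty$. Our cycle has finitely many branches at $(p,\infty)$, so we may treat the pairs $(v,x)$ one at a time.

Suppose that some $x_i$ is zero. Choose $0\ne y\in X_I$ with $y_j=0$ for $j\ne i$. Then $b(x,y)$ is a unit near $p$, and \eqref{branch} gives $b(x,y)=q_E^{\nu_iy_i}$. The closure of this locus can contain $(p,\infty)$ only if $\nu_i=0$ and $b(x,y)=1$ at $p$. By Lemma \ref{codim}~ii) this is not so for very general $p$.

If no $x_i$ is zero, the map $t\mapsto\prod v_i(t_i)^{nx_i}$ is an isogeny onto $T$ of degree $n^{|I|}|H_I|\prod|x_i|$. For fixed $q_E$ this is the number of solutions of \eqref{branch} over each point of the smooth locus $c(x)=0$ in the stratum. For these solutions $|t_i|$ is comparable to $|q_E|^{\nu_i/(nx_i)}$. They all tend to $t=0$ if every $\nu_ix_i$ is positive, and otherwise none does.
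\end{proof}

\begin{lemma}\label{transversal}
For $\psi\co S'\to\Scal$ as in Section 3 we have $\psi^*z_d=z_d$.
\end{lemma}

\begin{proof}
Consider a point of the closed cycle defining $z_d$ that lies in a stratum of $\Scal$ of rank $r$. There $f$ specializes to a non-zero homomorphism $E\to G$. The induced map $f'\co E\to A'$ is non-zero, which confines $A'$ to a countable union of subvarieties of codimension $g-r$. The extension $G$ splits over $E$, so $\hat f'\circ c=0$, which imposes $r$ further conditions. Thus the cycle meets each stratum in codimension at least $g$ within that stratum. Its inverse image then meets the boundary of $S'$ in a set of codimension greater than $g$ in $S'$. Over the interior $\psi$ is \'etale, and the lemma follows.
\end{proof}

Let $\tilde M_{2g}$ be the space of quasimodular forms of weight $2g$, that is, the part of weight $2g$ of $\QQ[E_2,E_4,E_6]\subset\QQ[[q]]$.

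\begin{theorem}\label{modular}
For every toroidal compactification $\tilde\Acal_g$ we have
$$(-1)^g\lambda_g+\sum_{d\ge1}z_d\,q^d\in\tilde M_{2g}\otimes CH^g(\tilde\Acal_g).$$
\end{theorem}

\begin{proof}
Choose $S'$ so that it also dominates $\tilde\Acal_g$. By Lemma \ref{transversal} the statement for $\Scal$ implies the statement for $S'$, and by push-forward that for $\tilde\Acal_g$. So we work on $\Scal$, and we call the series $Z(q)$.

For $\gamma'\in\QQ/\ZZ$ and a quasi-polynomial $f$ of one variable put
$$P_{\gamma'}f=\sum_{x\in\ZZ,\ \nu\in\gamma'+\ZZ,\ \nu x>0}|x|\,f(x)\,q^{\nu x}.$$
In the products below the factor with index $j$ acts on the variable $x_j$. Lemma \ref{degenerate}, followed by \eqref{mastereq} and \eqref{subgroup}, gives
$$Z(q)=\sum_I\sum_{\gamma'\in H_I}\Bigl(\prod_{i\in I}P_{\gamma_i'}\Bigr)\beta_I=\sum_J\sum_{\gamma'\in H_J}\prod_{j\in J}\bigl(P_{\gamma_j'}+[\gamma_j'=0]\,R\bigr)\,\theta_J.$$

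Put $q^\nu=\ee(\nu\tau)$, with $\tau$ in the upper half plane. For $k\geq2$ consider the Eisenstein series
$$G_k(\gamma',\gamma)=\frac{(k-1)!}{(-2\pi\ii)^k}\sum_{\nu\in\gamma'+\ZZ}\ \sideset{}{'}\sum_{\mu\in\gamma+\ZZ}(\nu\tau+\mu)^{-k},$$
summed in this order and without the term $\nu=\mu=0$. We use the Lipschitz summation formula for $\nu\ne0$, and \eqref{Lerch} and \eqref{kappa} for $\nu=0$. This gives
$$\bigl(P_{\gamma'}+[\gamma'=0]R\bigr)\bigl(\ee(\gamma x)x^{k-2}\bigr)=G_k(\gamma',\gamma).$$
Hence the coefficient of a monomial $\prod x_j^{k_j-2}$ of $\Theta_J$ occurs in $Z(q)$ multiplied by
\begin{equation}\label{eis}
\sum_{(\gamma',\gamma)\in H_J\times H_J}\ \prod_{j\in J}G_{k_j}(\gamma_j',\gamma_j).
\end{equation}
Here $\sum k_j=2g$, because $\Theta_J$ is homogeneous of degree $2g-2|J|$.

Add $1/(4\pi\operatorname{Im}\tau)$ to each series of weight $2$. Then $\mathrm{SL}_2(\ZZ)$, acting in weight $k$, permutes the $G_k(\gamma',\gamma)$ through its linear action on the pairs $(\gamma',\gamma)$. That action preserves $H_J\times H_J$. So \eqref{eis} is the holomorphic part of an almost holomorphic modular form of weight $2g$ for $\mathrm{SL}_2(\ZZ)$, and by \cite{KZ} it lies in $\tilde M_{2g}\otimes\CC$. As the coefficients of $Z(q)$ are rational classes, the theorem follows.
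\end{proof}

\begin{corollary}\label{finite}
There are finitely many rational numbers $\alpha_d$, depending only on $g$, such that
$$\lambda_g=(-1)^g\sum_{d\ge1}\alpha_d\,z_d$$
on every toroidal compactification. Any $\alpha_d$ will do for which $c_0=\sum\alpha_dc_d$ holds for all forms $\sum c_dq^d\in\tilde M_{2g}$. Moreover, the $z_d$ span a space of finite dimension, and in it
$$\lambda_g=\frac{|\zeta(1-2g)|}2\,\lim_{d\to\infty}\frac{z_d}{\sum_{m\mid d}m^{2g-1}}.$$
\end{corollary}

\begin{proof}
The space $\tilde M_{2g}$ contains no non-zero constant, so the linear forms $c_d$ with $d\ge1$ span its dual. This gives the $\alpha_d$. An element of $\tilde M_{2g}$ is the sum of $c_0E_{2g}$, a cusp form and derivatives of forms of lower weight. The coefficients of the last two are $o(d^{2g-1})$. The $d$th coefficient of $E_{2g}$ is $2\zeta(1-2g)^{-1}\sum_{m\mid d}m^{2g-1}$, and the limit formula follows.
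\end{proof}

\begin{example}
For $g=1,2,3$ respectively we have
$$24\,\lambda_1=z_1,\qquad720\,\lambda_2=z_2-6z_1,\qquad20160\,\lambda_3=z_3-8z_2+60z_1.$$
On $\Acal_g'$ only the terms \eqref{eis} with $|J|=1$ survive, and the series becomes $(-1)^g\lambda_gE_{2g}$. Its coefficient of $q$ gives \eqref{EG} for the locus of products with $E$.
\end{example}

\begin{remark}
Theorems \ref{perfect} and \ref{effective} hold, with the same proofs, for any projective toroidal compactification whose rays have rank one. If there are rays of higher rank, Corollary \ref{finite} still exhibits $\lambda_g$ as a limit of effective classes. We do not know whether it is then always effective.
\end{remark}

\end{document}
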